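\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{A Uniqueness Theorem for Special Lagrangian\\ Tangent Cones with Arbitrary Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
To show that a degenerating family of calibrated submanifolds comes from gluing, one must know that it is close to a single cone on all intermediate scales. This, like the uniqueness of tangent cones, is understood when the cone has a smooth link. We prove both statements for exact special Lagrangian currents near any rigid cone of multiplicity one, with no hypothesis on the singular set of the cone. We also give rigid cones which are not cylinders and have singular strata of arbitrary depth.

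\section{Introduction}
Donaldson's description of concentrated instantons \cite{Donaldson} has three parts: one extracts a bubble, identifies it, and controls the neck between the bubble and the rest of the manifold. With the moduli space of special Lagrangian submanifolds in mind, Imagi \cite{Imagi} carried out the third part for calibrated submanifolds. He showed that if such a submanifold of an annulus is close to a cone at both ends, then it is close to that cone everywhere. The cone must have a smooth link, because the proof rests on the \L{}ojasiewicz inequality of Simon \cite{Simon}.

A limit of special Lagrangian submanifolds is however only an integral current, and the links of its tangent cones may be singular. In that case it is not known in general whether the tangent cone is unique. For smooth links of multiplicity one, uniqueness is due to Allard and Almgren \cite{AA} under an integrability hypothesis, and to Simon \cite{Simon} without it. It also holds in dimension two \cite{White}, for complex and pseudo-holomorphic cycles \cite{Bellettini}, and at $\mathcal H^{m-2}$-almost every point of an area-minimizing $m$-current \cite{DMS}. The other results that we know of treat singular links of a prescribed shape:
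\begin{itemize}
\item Simon \cite{Simon2} and Sz\'ekelyhidi \cite{Sz} treat certain cylinders $\R^k\times C'$ in codimension one, where $C'$ has a smooth link.
\item Collins and Li \cite{CL} treat exact special Lagrangian currents and integrable cylinders $\R^k\times C'$, where $C'$ has a smooth connected link. Ye \cite{Ye} determines the nearby singular set when $C'$ is stable.
\item Li \cite{Li} treats special Lagrangian cones in $\C^3$ over integrable immersed surfaces with transverse double points, under a condition on the pattern of the double points.
\end{itemize}
In each case one compares the current with a model cone, and uses the shape of the singular set to control the comparison near it. We shall show that for exact special Lagrangian currents and rigid cones the shape of the singular set is irrelevant.

Let $m\ge3$. By a \emph{special Lagrangian cycle} we mean a special Lagrangian locally integral $m$-current $L$ without boundary. As in \cite{CL} we call $L$ \emph{exact} if the Liouville form is exact on its regular set $\reg L$. Let $C$ be a special Lagrangian cone in $\C^m$, and put $\Sigma=\reg C\cap S^{2m-1}$. Extending the terminology of Joyce \cite{Joyce}, we call $C$ \emph{rigid} if:
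\begin{itemize}
\item[(R1)] $C$ has multiplicity one on $\reg C$, and $\Sigma$ is connected;
\item[(R2)] every solution of $-\Delta_\Sigma\varphi=2m\varphi$ with $\varphi,\nabla\varphi\in L^2(\Sigma)$ is the restriction of a Hermitian quadratic form on $\C^m$.
\end{itemize}
Condition (R2) says that the Legendrian Jacobi fields of the link which have finite-energy potentials are rotations. We write $L_r=r^{-1}L$, and $\dist$ for a weak distance between mass measures on the annulus $1/2<|x|<2$. It is defined in \S\ref{statement}, together with a spectral gap $\kappa_C\in(0,1]$.

\begin{thm}\label{tangent}
Let $C$ be a rigid cone, and $0<\kappa<\kappa_C$.
\begin{itemize}
\item[\rm(i)] Let $L$ be a special Lagrangian cycle in an almost Calabi--Yau manifold, exact near a point $p$. If $C$ is a tangent cone to $L$ at $p$, then it is the only one, and $\dist(L_r,C)=O(r^\kappa)$ as $r\to0$ in Darboux coordinates centred at $p$.
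\item[\rm(ii)] Let $L$ be a special Lagrangian cycle in $\C^m$, exact outside a ball. If $C$ is a tangent cone to $L$ at infinity, then it is the only one, and $\dist(L_r,C)=O(r^{-\kappa})$ as $r\to\infty$.
\end{itemize}
\end{thm}

The corresponding extension of Imagi's theorem is the following.

\begin{thm}\label{neck}
For every rigid cone $C$ and every $\delta>0$ there is $\epsilon>0$ with the following property. Let $0<a\le b$, and let $L$ be an exact special Lagrangian cycle in $\{a/8<|x|<8b\}\subset\C^m$. If $\dist(L_r,C)\le\epsilon$ for $r\in[a/4,a]\cup[b,4b]$, then $\dist(L_r,C)\le\delta$ for all $r\in[a,b]$.
\end{thm}

The estimate behind these theorems also shows that a bubble matches the limit as a gluing construction requires, with no deformation or rotation along the neck.

\begin{cor}\label{bubble}
Let $L^j$ be exact special Lagrangian cycles in a Darboux ball about $p$ in an almost Calabi--Yau manifold, converging to a cycle $L$ which has a rigid tangent cone $C$ at $p$. Suppose that $s_j\to0$, and that $L^j_{s_j}$ converges to a cycle $M$ in $\C^m$ whose density at infinity is that of $C$. Then $\dist(M_r,C)=O(r^{-\kappa})$ as $r\to\infty$, for every $\kappa\in(0,\kappa_C)$.
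\end{cor}

\begin{rem}
The link of $C$ may have self-intersections, branch points and singularities of codimension two. It need not be stratified, and nothing is required of its own tangent cones. In \S\ref{examples} we give rigid cones in $\C^{3n+1}$, for every $n$ prime to $3$, which split off no line and whose links have $n-1$ nested singular strata. For $n\ge2$ none of the results listed above applies to them.
\end{rem}

\begin{rem}
We do not settle the uniqueness problem for all special Lagrangian cycles: our proof needs exactness, multiplicity one and rigidity. In particular it does not recover the integrable non-rigid cases of \cite{CL,Li}. Rigidity cannot simply be omitted from Theorem \ref{tangent}, since Chen and Lien \cite{ChenLien} have constructed exact special Lagrangians converging logarithmically to the Harvey--Lawson cones in $\C^8$ and $\C^9$.
\end{rem}

The idea of the proof is never to estimate the difference between $L$ and a cone. We estimate only the velocity of the family $L_r$, which is the normal part $x^\perp$ of the position vector. For smooth links, growth estimates for the velocity appear in \cite{Simon,Imagi}. If $L$ is exact then $Jx^\perp$ is the gradient of a harmonic function $\beta$ on $L$ itself, and such a function cannot concentrate on a set of small mass. This use of $\beta$ is due to Collins and Li \cite{CL}; see also Neves \cite{Neves}. We show that $\beta$ alone suffices. After normalization it converges to a harmonic function on $C$, and the velocity decays at a power rate unless that function is homogeneous of degree two. By (R2), this would mean that $L_r$ is rotating to first order. One usually removes such a term by rotating the model cone. We exclude it instead by the conservation of angular momentum, which holds on every stationary varifold, whatever its singularities.

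The plan of the paper is as follows:
\begin{itemize}
\item \S\ref{statement} fixes the notation and states the main estimate, Theorem \ref{main}.
\item \S\ref{monotonicity} bounds the motion of $L_r$ by an energy.
\item \S\ref{potential} proves the growth estimate for $\beta$.
\item \S\ref{completion} proves Theorem \ref{main} and deduces the results above.
\item \S\ref{examples} constructs the examples.
\end{itemize}

\section{Statement of Main Result}\label{statement}
Let $\omega,J',g',\Omega'$ be the standard symplectic form, complex structure, metric and holomorphic volume form of $\C^m$. We write $x$ for the position vector field, $|x|$ for its Euclidean length, and
\[
\lambda=x\lrcorner\,\omega,\qquad B(r)=\{|x|<r\},\qquad A(a,b)=\{a<|x|<b\}.
\]
In Darboux coordinates, an almost Calabi--Yau structure is a complex structure $J$ for which $\omega$ is K\"ahler, with a nowhere vanishing holomorphic $(m,0)$-form $\Omega$. There is a unique metric $g=\psi^2\omega(\cdot,J\cdot)$, $\psi>0$, for which $\Omega$ has modulus one on unitary frames. Then $\re\Omega$ is a calibration for $g$, and special Lagrangian cycles are those calibrated by it \cite{HL,Joyce}. They are locally area-minimizing, hence stationary. The mass measure $\|L\|$, the decomposition $x=x^T+x^\perp$ along $L$, and all norms on $L$ other than $|x|$ are taken with respect to $g$.

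We call $\Omega$ \emph{$\eta$-flat} if it is defined on $B(1/\eta)$, equals $\Omega'$ at $0$, and satisfies $|D^k\Omega|\le c_m\eta^k$ for $1\le k\le5$. Here $c_m$ is fixed so small that $g'/2\le g\le2g'$ and $1/2\le\psi\le2$. We then have
\begin{equation}\label{flat}
|g-g'|+|J-J'|+|\psi-1|+|x||Dg|\le c\eta|x|.
\end{equation}
The case $\eta=0$ is that of $\Omega'$. Every point of an almost Calabi--Yau manifold has Darboux coordinates in which a positive constant multiple of $\Omega$ is $\eta$-flat for some $\eta$, and we always use such coordinates. If $L$ is special Lagrangian for an $\eta$-flat form, then $L_r$ is special Lagrangian for an $r\eta$-flat form. Put
\begin{gather*}
\dist(L,L')=\sup\Bigl\{\Bigl|\int f\,d\|L\|-\int f\,d\|L'\|\Bigr| : f\in C^1_c\bigl(A(\tfrac12,2)\bigr),\ |Df|\le1\Bigr\},\\
E(L;a,b)=\int_{A(a,b)}\frac{|x^\perp|^2}{|x|^{m+2}}\,d\|L\|.
\end{gather*}

We use the following known results.
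\begin{itemize}
\item[(K1)] The singular set of an area-minimizing integral $m$-current in a smooth Riemannian manifold has Hausdorff dimension at most $m-2$ \cite{Almgren}. It is countably $(m-2)$-rectifiable \cite{DMS}, and so has $\sigma$-finite $\mathcal H^{m-2}$-measure. We need the last fact only for the cone $C$.
\item[(K2)] On a $d$-dimensional submanifold of Euclidean space with mean curvature $\mathbf H$, compactly supported Lipschitz functions satisfy $\|f\|_{L^{d/(d-1)}}\le c(d)\int(|\nabla f|+|\mathbf H||f|)$ \cite{MS}. The same holds in a Riemannian manifold if the support of $f$ has small volume compared with the scale set by the ambient curvature and injectivity radius \cite{HS}. In particular it holds for $g$ on a given bounded set with a given mass bound, once $\eta$ is small.
\item[(K3)] Let $L^j$ be special Lagrangian cycles for $\eta_j$-flat forms, with $\eta_j\to0$. Suppose that $\|L^j\|\to\|C\|$ on an open annulus $A$, where $C$ has multiplicity one. By Allard's theorem \cite{Allard}, for each open $G\Subset\reg C\cap A$ and large $j$, the cycle $L^j$ contains a graph of multiplicity one over $G$, which lies in $\reg L^j$ and tends to $G$ in $C^2$. Given a compact $A'\subset A$ and $\tau>0$, we can choose $G$ so that the rest of $L^j$ has mass less than $\tau$ in $A'$ for large $j$.
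\end{itemize}

Let $W^{1,2}(\Sigma)$ be the space of functions $\varphi$ with $\varphi,\nabla\varphi\in L^2(\Sigma)$.

\begin{prop}\label{spectrum}
Let $C$ be a special Lagrangian cone of multiplicity one. Then $C_c^\infty(\Sigma)$ is dense in $W^{1,2}(\Sigma)$, and the inclusion $W^{1,2}(\Sigma)\subset L^2(\Sigma)$ is compact.
\end{prop}
\begin{proof}
By (K1) and slicing, the compact set $S=\sing C\cap S^{2m-1}$ is a countable union of sets $S_i$ of finite $\mathcal H^{m-3}$-measure. By monotonicity, a ball of radius $\rho$ meets $\Sigma$ in volume at most $c\rho^{m-1}$.

Fix $i$, and cover $S_i$ by open balls of radii $\rho_k\le\rho$ with $\sum\rho_k^{m-3}$ bounded independently of $\rho$. Take the supremum of the usual cut-off functions, equal to $1$ on these balls and supported in their doubles. It has bounded Dirichlet integral on $\Sigma$, and $L^2$-norm $O(\rho)$. It therefore tends weakly to $0$ in $W^{1,2}(\Sigma)$ as $\rho\to0$. By Mazur's lemma some finite convex combination $u_i$ of these functions has norm less than $2^{-i}\tau$, for any given $\tau>0$. Then $u=\min\{1,\sum_{i\ge1} u_i\}$ equals $1$ near $S$ and has norm at most $\tau$.

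If $\varphi\in W^{1,2}(\Sigma)$ is bounded, then $(1-u)\varphi$ has compact support in $\Sigma$ and tends to $\varphi$ as $\tau\to0$. Truncation and smoothing give the first assertion. By (K2) it follows that $W^{1,2}(\Sigma)$ embeds in $L^p(\Sigma)$ for some $p>2$. Since $\Sigma$ has finite volume, Rellich's theorem on compact subsets gives the second assertion.
\end{proof}

Hence $L^2(\Sigma)$ has an orthonormal basis of eigenfunctions $\varphi_k\in W^{1,2}(\Sigma)$ of $-\Delta_\Sigma$. We write the eigenvalues as $\gamma_k(\gamma_k+m-2)$, where $0\le\gamma_k\to\infty$. The eigenvalue $2m$ corresponds to $\gamma_k=2$. Put
\[
\kappa_C=\min\bigl(\{1\}\cup\{|\gamma_k-2|:\gamma_k\ne2\}\bigr)>0.
\]

\begin{thm}\label{main}
Let $C$ be a rigid cone, and $0<\kappa<\kappa_C$. There are $\epsilon_0,c_0,\theta>0$, depending only on $C$ and $\kappa$, such that if:
\begin{itemize}
\item[\rm(A0)] $0<\epsilon<\epsilon_0$ and $0<a\le b$;
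\item[\rm(A1)] $\Omega$ is $\eta$-flat, with $\eta b\le\epsilon$;
\item[\rm(A2)] $L$ is a special Lagrangian cycle in $A(a/4,4b)$, with $E(L;a/4,4b)\le\epsilon$;
\item[\rm(A3)] there is a smooth function $\beta$ on $\reg L$ with $|\lambda-d\beta|\le a^2/|x|$ on $\reg L$;
\item[\rm(A4)] $\dist(L_{r_0},C)\le\epsilon$ for some $r_0\in[a,b]$,
\end{itemize}
then for $a\le r\le r'\le b$ we have
\begin{equation}\label{conclusion}
\dist(L_r,L_{r'})\le c_0\epsilon^\theta\bigl((a/r)^\kappa+(r'/b)^\kappa\bigr).
\end{equation}
\end{thm}

\begin{rem}
Exact cycles satisfy (A3). The condition also allows $\lambda|_L$ to be cohomologous to a dilation-invariant ambient form of size $a^2$, as one expects on the neck around a non-exact bubble.
\end{rem}

From now on $c$ denotes a positive constant, varying from line to line, which depends only on $C$ and $\kappa$ unless we say otherwise.

\section{A Monotonicity Formula}\label{monotonicity}
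Let $L$ be a special Lagrangian cycle for an $\eta$-flat form, and $f$ a $C^1$ function compactly supported in the domain of $L$. By \eqref{flat}, the tangential divergence of $fx$ is $df(x^T)+mf+O(\eta|x||f|)$. Since $L$ is stationary,
\begin{equation}\label{first}
\Bigl|\int\bigl(df(x^T)+mf\bigr)\,d\|L\|\Bigr|\le c\eta\int|f||x|\,d\|L\|.
\end{equation}
The next formula plays the part of the Hofer-type formula of \cite{Imagi}.

\begin{prop}
Put $d\nu=|x|^{-m}d\|L\|$ and $\mathfrak e=|x^\perp|^2/|x|^2$. If $\zeta=\zeta(\log|x|)$ is a $C^1$ function compactly supported in an annulus in the domain of $L$, then
\begin{equation}\label{hofer}
\Bigl|\int\bigl(\zeta'+(m\zeta-\zeta')\mathfrak e\bigr)\,d\nu\Bigr|\le c\eta\int(|\zeta|+|\zeta'|)|x|\,d\nu.
\end{equation}
\end{prop}
\begin{proof}
Take $f=\zeta|x|^{-m}$ in \eqref{first}. Then $df(x^T)=(\zeta'-m\zeta)|x|^{-m-2}g'(x,x^T)$, and $g'(x,x^T)=|x|^2(1-\mathfrak e+O(\eta|x|))$.
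\end{proof}

If $L$ is a cycle in a ball, the choice $f=(\max\{|x|,r\}^{-m}-r'^{-m})_+$ gives in the same way the usual formula
\begin{equation}\label{balls}
E(L;r,r')\le\frac{\|L\|(B(r'))}{r'^m}-\frac{\|L\|(B(r))}{r^m}+c\Lambda\eta r'.
\end{equation}
Here $\Lambda=\sup_{s\le r'}s^{-m}\|L\|(B(s))$. For small $r'$ it is bounded in terms of the mass in a fixed ball, by the standard monotonicity formula.

\begin{prop}\label{mass}
Let $L$ be a special Lagrangian cycle in $A(1/4,4)$ with $E(L;1/4,4)\le1$ and $\dist(L,C)\le1$. If $\eta$ is small, then $\|L\|(A(1/3,3))\le c$.
\end{prop}
\begin{proof}
The bound on $\dist(L,C)$ bounds the mass in $A(3/4,3/2)$. Take $\zeta\ge0$ supported in $[\log\frac34,\log\frac72]$, with $\zeta(t)=(\log\frac72-t)_+^2$ for $t\ge0$. For $t\ge0$ we have $0\le\zeta\le-c\zeta'$. So \eqref{hofer} gives
\[
\int_{|x|\ge1}|\zeta'|\,d\nu\le c+c\eta\int_{|x|\ge1}|\zeta'|\,d\nu.
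\]
For small $\eta$ this bounds the mass in $A(1,3)$. The mass in $A(1/3,1)$ is bounded in the same way, with $\zeta(t)=(t-\log\frac27)_+^2$ for $t\le0$.
\end{proof}

\begin{lem}\label{drift}
Let $L$ be a special Lagrangian cycle in $A(r/4,4r')$, with $\|L_s\|(A(1/2,2))\le c$ for all $s\in[r,r']$. Then
\[
\dist(L_r,L_{r'})\le c\int_r^{r'}\bigl(E(L;s/2,2s)^{1/2}+\eta s\bigr)\frac{ds}s.
\]
\end{lem}
\begin{proof}
Let $f$ be as in the definition of $\dist$. We have $\int f\,d\|L_s\|=s^{-m}\int f(x/s)\,d\|L\|$. Differentiating, and using \eqref{first} for $L_s$, we get
\[
s\frac d{ds}\int f\,d\|L_s\|=-\int\bigl(mf+df(x)\bigr)\,d\|L_s\|=-\int df(x^\perp)\,d\|L_s\|+O(\eta s).
\]
Now apply the Cauchy--Schwarz inequality and integrate in $s$.
\end{proof}

\section{Estimates for the Potential}\label{potential}
Put $W=Jx^\perp$. Since $L$ is Lagrangian, $W$ is tangent to $\reg L$, and $\lambda|_L=\psi^{-2}g(W,\cdot)$. If $\beta$ is a smooth function on $\reg L$, and $V$ is the vector field dual to $\lambda|_L-d\beta$, then
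\begin{equation}\label{W}
W=\psi^2(\nabla\beta+V).
\end{equation}
Call a locally Lipschitz function $f$ on $\reg L$ \emph{admissible} if $f$ and $\nabla f$ are bounded and $f$ vanishes outside a compact subset of the domain of $L$. It need not vanish near $\sing L$. In the flat case, the first inequality below says that a primitive of $\lambda|_L$ is weakly harmonic, as in \cite{CL}.

\begin{prop}
Every admissible $f$ satisfies
\begin{equation}\label{harmonic}
\Bigl|\int g(\nabla f,W)\,d\|L\|\Bigr|\le c\eta\int|f||x|\,d\|L\|.
\end{equation}
Under the smallness condition of {\rm(K2)} it also satisfies
\begin{equation}\label{sobolev}
\|f\|_{L^{m/(m-1)}}\le c\|\nabla f\|_{L^1},\qquad\|f\|_{L^{2m/(m-2)}}\le c\|\nabla f\|_{L^2}.
\end{equation}
\end{prop}
\begin{proof}
An oriented orthonormal frame $e_1,\dots,e_m$ of $\reg L$ is unitary, and $\Omega(e_1,\dots,e_m)=1$. Hence $(Je_k)\lrcorner\im\Omega=e_k\lrcorner\vol$ on $\reg L$. Since $\im\Omega|_L=0$, we obtain $W\lrcorner\vol=-(x\lrcorner\im\Omega)|_L$. As $d\Omega=0$, differentiation gives
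\[
(\Div W)\vol=-(\mathcal L_x\im\Omega-m\im\Omega)|_L.
\]
The coefficients of $\mathcal L_x\Omega-m\Omega$ are the derivatives along $x$ of those of $\Omega$. So $|\Div W|\le c\eta|x|$. This proves \eqref{harmonic} when $f$ has compact support in $\reg L$. For such $f$ the first inequality in \eqref{sobolev} is (K2), since $\reg L$ is minimal; a component of multiplicity $Q$ is counted as $Q$ copies.

By (K1) we have $\mathcal H^{m-1}(\sing L)=0$, and by monotonicity balls of radius $\rho$ have mass $O(\rho^m)$ locally. So, on any compact subset of the domain, there are Lipschitz functions $0\le\chi_k\le1$ vanishing near $\sing L$, with $\chi_k\to1$ almost everywhere and $\int|\nabla\chi_k|\,d\|L\|\to0$. Apply the two inequalities to $\chi_kf$. As $f$, $\nabla f$ and $W$ are bounded on the support, we may let $k\to\infty$. The second inequality in \eqref{sobolev} follows from the first, applied to $|f|^{2(m-1)/(m-2)}$.
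\end{proof}

Suppose that $|V|\le\xi/|x|$. Let $\chi$ be a smooth function compactly supported in an annulus in the domain of $L$, and suppose that $\beta$ is bounded on its support. Take $f=\chi^2\beta$ in \eqref{harmonic}, substitute $\nabla\beta=\psi^{-2}W-V$, and use the Cauchy--Schwarz inequality. This gives
\begin{equation}\label{caccioppoli}
\int\chi^2|W|^2\,d\|L\|\le c(\chi)\int_{\operatorname{spt}\chi}(\beta^2+\eta^2+\xi^2)\,d\|L\|.
\end{equation}
The boundedness of $\beta$ will come from the next lemma.

\begin{lem}\label{diameter}
Let $C$ satisfy {\rm(R1)}. There is $\delta_1>0$ with the following property. Let $\eta\le\delta_1$, and let $L$ be a special Lagrangian cycle in $A(1/8,8)$ with $\dist(L_r,C)\le\delta_1$ for $1/4\le r\le4$. Then $\reg L$ meets $A(1,2)$, and any two points of $\reg L\cap\{1/2\le|x|\le2\}$ are joined by a path in $\reg L$ of length at most $c$.
\end{lem}
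\begin{proof}
It suffices to consider a sequence $L^j$ satisfying the hypotheses with $\delta_1\to0$, and to prove the conclusion for large $j$ with a constant independent of $j$. We have $\|L^j\|\to\|C\|$ on $A(1/8,8)$, so the first assertion is clear.

Let $y\in\reg L^j$ with $1/2\le|y|\le2$. Let $u$ be the intrinsic distance from $y$ in $\reg L^j$, infinite on the other components, and let $v(s)>0$ be the mass of $\{u<s\}$. For $s\le1/8$ this set lies in $A'=\{1/4\le|x|\le4\}$. Apply the first inequality of \eqref{sobolev} to the admissible function $\min\{1,(s+h-u)_+/h\}$, and let $h\to0$. We get $v^{(m-1)/m}\le cv'$ almost everywhere on $(0,1/8)$. As $v$ is increasing, it follows that $v(1/8)\ge c_1$ for some $c_1=c_1(m)>0$.

Since $\Sigma$ is connected, it is exhausted by connected smooth domains $G_0\Subset\Sigma$. Choose $G=\{r\sigma:1/5<r<5,\ \sigma\in G_0\}$ as in (K3), with $\tau=c_1$. For large $j$, each of the sets $\{u<1/8\}$ must then meet the graph over $G$. This graph is connected and has bounded intrinsic diameter, which proves the lemma.
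\end{proof}

We come to the key step. For $i\in\Z$ put
\[
N_i(\beta)=\Bigl(2^{-i(m+4)}\int_{2^i\le|x|<2^{i+1}}\beta^2\,d\|L\|\Bigr)^{1/2}.
\]
When $L$ is replaced by $L_r$, we replace $\beta$ by $r^{-2}\beta(r\,\cdot)$ and $\xi$ by $r^{-2}\xi$. For $r=2^i$ this turns $N_{i+k}$ into $N_k$.

\begin{lem}\label{growth}
Let $C$ be rigid, and $0<\kappa'<\kappa_C$. There is an integer $K\ge2$ such that if:
\begin{itemize}
\item[\rm(P1)] $\Omega$ is $\eta$-flat, with $\eta\le4^{-K}$;
\item[\rm(P2)] $L$ is a special Lagrangian cycle in $A(2^{-K-2},2^{K+2})$, and $\dist(L_r,C)\le1/K$ for $2^{-K-1}\le r\le2^{K+1}$;
\item[\rm(P3)] $\beta$ is a smooth function on $\reg L$ with $|\lambda-d\beta|\le\xi/|x|$,
\end{itemize}
then
\begin{equation}\label{growth estimate}
N_0(\beta)\le\max\Bigl\{\frac12\max_{|i|\le K}2^{-\kappa'|i|}N_i(\beta),\ K(\eta+\xi)\Bigr\}.
\end{equation}
\end{lem}
\begin{proof}
Suppose that for every $K$ there are $\Omega_K,\eta_K,L^K,\beta_K,\xi_K$ violating \eqref{growth estimate}. Then $\|L^K\|\to\|C\|$ on $\C^m\setminus\{0\}$. Put $n_K=N_0(\beta_K)$ and $u_K=\beta_K/n_K$. We have
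\begin{equation}\label{normalized}
N_0(u_K)=1,\qquad N_i(u_K)\le2^{1+\kappa'|i|}\ \ (|i|\le K),\qquad\frac{\eta_K+\xi_K}{n_K}\le\frac1K.
\end{equation}

\emph{Step 1: $u_K$ converges without concentration.} Fix a compact annulus $A'$. By Lemma \ref{diameter}, for large $K$ the function $\beta_K$ is bounded on a neighbourhood of $A'$. So \eqref{caccioppoli}, \eqref{W} and \eqref{normalized} bound $\nabla u_K$ in $L^2$ on a neighbourhood of $A'$, uniformly in $K$. By \eqref{sobolev}, $u_K$ is then bounded in $L^{2m/(m-2)}$ on $A'$. By H\"older's inequality, every Borel set $Z\subset A'$ with $\|L^K\|(Z)\le\tau$ satisfies
\begin{equation}\label{small}
\int_Zu_K^2\,d\|L^K\|\le c(A')\tau^{2/m},\qquad\int_Z|\nabla u_K|\,d\|L^K\|\le c(A')\tau^{1/2}.
\end{equation}

Transfer $u_K$ to compact subsets of $\reg C\setminus\{0\}$ by the graphs of (K3). A subsequence converges to a function $u$, weakly in $W^{1,2}_{\rm loc}$ and strongly in $L^2_{\rm loc}$. By \eqref{W}, \eqref{harmonic} and \eqref{normalized}, $u$ is harmonic. By lower semicontinuity, $u$ and $\nabla u$ are square integrable on $\reg C\cap A'$ for every $A'$. By (K3) and \eqref{small}, the complement of the graphs contributes nothing in the limit. Therefore
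\begin{equation}\label{limit}
N_0(u)=1,\qquad N_i(u)\le2^{1+\kappa'|i|}\quad(i\in\Z),
\end{equation}
and for every continuous vector field $Y$ compactly supported in $\C^m\setminus\{0\}$,
\begin{equation}\label{pairing}
\frac1{n_K}\int g_K(W_K,Y)\,d\|L^K\|\longrightarrow\int g'(\nabla u,Y)\,d\|C\|.
\end{equation}
Here we have used \eqref{W} and $V_K/n_K\to0$.

\emph{Step 2: $u$ is a Hermitian form.} Put $f_k(r)=\int_\Sigma u(r\sigma)\varphi_k(\sigma)\,d\sigma$. Test $\Delta u=0$ against $\chi(r)\varphi(\sigma)$, where $\chi\in C_c^\infty(0,\infty)$ and $\varphi\in C_c^\infty(\Sigma)$. By Proposition \ref{spectrum} we may let $\varphi\to\varphi_k$ in $W^{1,2}(\Sigma)$. For almost every $r$ we have $u(r\,\cdot)\in W^{1,2}(\Sigma)$, so we may use this function in the weak equation for $\varphi_k$. We obtain
\[
f_k''+\frac{m-1}rf_k'-\frac{\gamma_k(\gamma_k+m-2)}{r^2}f_k=0.
\]
Hence $f_k=p_kr^{\gamma_k}+q_kr^{2-m-\gamma_k}$ for some constants $p_k,q_k$. By \eqref{limit},
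\[
\int_{2^i}^{2^{i+1}}\bigl|p_kr^{\gamma_k-2}+q_kr^{-m-\gamma_k}\bigr|^2\frac{dr}r\le c\,4^{\kappa'|i|}\qquad(i\in\Z).
\]
Letting $i\to-\infty$ gives $q_k=0$, since $\kappa'<m$. Letting $i\to\pm\infty$ then gives $p_k=0$ unless $|\gamma_k-2|\le\kappa'$, that is, unless $\gamma_k=2$. Thus $u=r^2\varphi$, where $\varphi\in W^{1,2}(\Sigma)$ is a non-zero eigenfunction with eigenvalue $2m$. By (R2), $u$ is the restriction of $\frac12\omega(Tx,x)$ for some $T\in\mathfrak u(m)$. In particular $\nabla u$ is the tangential part of $J'Tx$.

\emph{Step 3: conservation of angular momentum.} Take $h\in C_c^\infty(0,\infty)$ with $h\ge0$ and $h\not\equiv0$, and consider the vector field $h(|x|)Tx$. Since $T$ is skew-symmetric, \eqref{flat} shows that on the support of this field the tangential divergence of $Tx$ is $O(\eta_K)$, and that
\[
g'\bigl(x,(Tx)^T\bigr)=-g_K(x^\perp,Tx)+O(\eta_K)=-g_K(W_K,J'Tx)+O(\eta_K).
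\]
The stationarity of $L^K$ therefore gives
\[
\int\frac{h'(|x|)}{|x|}\,g_K(W_K,J'Tx)\,d\|L^K\|=O(\eta_K).
\]
Divide by $n_K$, and use \eqref{normalized}, \eqref{pairing} and Step 2. We find
\[
0=\int\frac{h'(|x|)}{|x|}|\nabla u|^2\,d\|C\|=\int_0^\infty h'(r)r^m\,dr\int_\Sigma\bigl(4\varphi^2+|\nabla\varphi|^2\bigr).
\]
The first factor on the right is $-m\int hr^{m-1}dr<0$, and the second is positive. This contradiction proves Lemma \ref{growth}.
\end{proof}

\section{Completion of the Proof}\label{completion}
\begin{proof}[Proof of Theorem \ref{main}]
Put $\kappa'=(\kappa+\kappa_C)/2$ and $\theta=(1-\kappa/\kappa')/2$. Let $\delta_1$ and $K$ be given by Lemmas \ref{diameter} and \ref{growth}, and put $\delta=\min\{\delta_1,1/K\}$. Take $\epsilon_0<\min\{\delta,4^{-K}\}$, small enough for Proposition \ref{mass} to apply.

Let $I=[r_-,r_+]$ be the largest interval in $[a,b]$ which contains $r_0$ and on which $\dist(L_r,C)\le\delta$. By Proposition \ref{mass} we have $\|L_s\|(A(1/3,3))\le c$ for $s\in I$. Put
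\[
w(s)=(r_-/s)^{\kappa'}+(s/r_+)^{\kappa'}.
\]
We claim that
\begin{equation}\label{claim}
E(L;s/2,2s)^{1/2}\le c\,w(s)\qquad(s\in I).
\end{equation}
Let $i_-$ be the least integer with $2^{i_-}\ge4r_-$, and $i_+$ the greatest with $2^{i_+}\le r_+/4$. If $s\in I$ lies outside $[2^{i_-+2},2^{i_+-2}]$, then $w(s)\ge1/c$, and \eqref{claim} follows from (A2). So we may suppose that this interval is non-empty and contains $s$.

By (A3) we have $|d\beta|\le c|x|$. For $i_-\le i\le i_+$, Lemma \ref{diameter} applies to $L_{2^i}$. It shows that the oscillation of $\beta$ on $\reg L\cap\{2^{i-1}\le|x|\le2^{i+1}\}$ is at most $c4^i$, and that consecutive ones of these sets meet. Add a constant to $\beta$ so that it vanishes at a point of the innermost set. Summing the oscillations, we get $|\beta|\le c4^i$ on the $i$-th set. Hence
\begin{equation}\label{bounded}
N_i(\beta)\le c\qquad(i_-\le i\le i_+).
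\end{equation}

Let $Q$ be the maximum of $N_i(\beta)/w(2^i)$ over $i_-\le i\le i_+$, and let $i$ attain it. If $i<i_-+K$ or $i>i_+-K$, then $w(2^i)\ge1/c$, so $Q\le c$ by \eqref{bounded}. Otherwise Lemma \ref{growth} applies to $L_{2^i}$, with $2^i\eta$ in place of $\eta$ and $\xi=4^{-i}a^2$. We have
\[
w(2^{i+k})\le2^{\kappa'|k|}w(2^i),\qquad2^i\eta+4^{-i}a^2\le\frac{2^i}{r_+}+\Bigl(\frac{r_-}{2^i}\Bigr)^2\le w(2^i).
\]
So \eqref{growth estimate} gives $Q\le\max\{Q/2,K\}$, and $Q\le K$. In both cases $N_k(\beta)\le c\,w(2^k)$ for all $i_-\le k\le i_+$. Now apply \eqref{caccioppoli} to $L_s$, with $\chi$ equal to $1$ on $A(1/2,2)$ and supported in $A(1/3,3)$. Since $|W|=|x^\perp|$, this proves \eqref{claim}.

The left-hand side of \eqref{claim} is also at most $\epsilon^{1/2}$, by (A2). Taking a weighted geometric mean of the two bounds, and using $\eta s\le\epsilon s/r_+$, we obtain
\[
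E(L;s/2,2s)^{1/2}+\eta s\le c\epsilon^\theta\bigl((r_-/s)^\kappa+(s/r_+)^\kappa\bigr)\qquad(s\in I).
\]
By Lemma \ref{drift} it follows that
\begin{equation}\label{on I}
\dist(L_r,L_{r'})\le c\epsilon^\theta\bigl((r_-/r)^\kappa+(r'/r_+)^\kappa\bigr)\qquad(r_-\le r\le r'\le r_+).
\end{equation}
With (A4) this gives $\dist(L_r,C)\le\epsilon+c\epsilon^\theta$ on $I$, which is less than $\delta$ if $\epsilon_0$ is small. The function $r\mapsto\dist(L_r,C)$ is continuous on $[a,b]$, so the maximality of $I$ forces $I=[a,b]$. Then \eqref{on I} is \eqref{conclusion}.
\end{proof}

In what follows we use that $\int f\,d\|L\|=L(f\re\Omega)$. Thus convergence of special Lagrangian cycles implies convergence of their mass measures. Conversely the mass measure determines the cycle, because the calibration determines the orientation.

\begin{proof}[Proof of Theorem \ref{tangent}]
Fix $\epsilon<\epsilon_0$.

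(i) Let $L_{r_j}\to C$ with $r_j\to0$. By \eqref{balls}, $E(L;0,r)$ is finite for small $r$, and so tends to $0$ with $r$. Hence for $b=r_0=r_j$ with $j$ large, (A0)--(A4) hold for every $a\le b$. Letting $a\to0$ in \eqref{conclusion}, we get $\dist(L_r,L_{r'})\le c(r'/b)^\kappa$ for $0<r\le r'\le b$. Letting $r\to0$ along the sequence, we get $\dist(L_{r'},C)\le c(r'/b)^\kappa$. Every tangent cone therefore agrees with $C$ on $A(1/2,2)$, and hence everywhere.

(ii) Let $L_{r_j}\to C$ with $r_j\to\infty$. The mass ratios of $L$ are bounded by monotonicity, so $E(L;1,\infty)<\infty$ by \eqref{balls}. For $a=r_0=r_j$ with $j$ large, (A0)--(A4) hold with $\eta=0$ for every $b\ge a$. In \eqref{conclusion} let $b\to\infty$, and then $r'\to\infty$ along the sequence. We get $\dist(L_r,C)\le c(a/r)^\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{neck}]
We allow more generally an $\eta$-flat form with $\eta b\le\epsilon$. By Theorem \ref{main} with $r_0=a$, it suffices to show that $E(L;a/4,4b)\to0$ as $\epsilon\to0$, uniformly in $a$, $b$ and $L$.

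Choose $\zeta\ge0$ equal to $1$ on $A(a/4,4b)$. Let it fall to $0$, with profiles independent of $a$ and $b$, on compact subsets of $A(a/8,a/4)$ and $A(4b,8b)$. The hypotheses at $r=a/4$ and $r=4b$ bound $\nu$ on the support of $\zeta'$. They also give $|\int\zeta'd\nu|\le c\epsilon$, since this integral vanishes for $C$. Moreover $\int|\zeta'|\mathfrak e\,d\nu\to0$ as $\epsilon\to0$, by (K3), since $\mathfrak e$ is bounded and vanishes on $\reg C$.

Apply \eqref{hofer} to $|x|\zeta$, and discard the non-negative term $(m-1)|x|\zeta\mathfrak e$. We get $\int|x|\zeta\,d\nu\le cb+c\eta b\int|x|\zeta\,d\nu$, so $\int|x|\zeta\,d\nu\le cb$. Applying \eqref{hofer} to $\zeta$ now gives
\[
mE(L;a/4,4b)\le\Bigl|\int\zeta'\,d\nu\Bigr|+\int|\zeta'|\mathfrak e\,d\nu+c\eta b\longrightarrow0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{bubble}]
Fix $\epsilon<\epsilon_0$. The mass ratios of $L$ at small radii and of $M$ at large radii have the same limit. By \eqref{balls} we can therefore choose $b$ small and $R_0$ large so that, for all large $j$,
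\[
\eta b\le\epsilon,\qquad\dist(L^j_b,C)\le\epsilon,\qquad E(L^j;R_0s_j/4,4b)\le\epsilon.
\]
Apply Theorem \ref{main} with $a=R_0s_j$. For fixed $R\ge R_0$ and $r\le b$, and for large $j$, it gives
\[
\dist(L^j_{Rs_j},L^j_r)\le c\bigl((R_0/R)^\kappa+(r/b)^\kappa\bigr).
\]
Let $j\to\infty$, and then let $r\to0$ along a sequence with $L_r\to C$. We obtain $\dist(M_R,C)\le c(R_0/R)^\kappa$.
\end{proof}

\section{Examples}\label{examples}
Cylinders $\R^k\times C'$ over cones which have smooth connected links and are stable in the sense of Joyce are rigid; see \cite{Ye}. We now give rigid cones of a different kind. Let
\[
H=\{z\in\C^3:|z_1|=|z_2|=|z_3|,\ z_1z_2z_3\ge0\}
\]
be the Harvey--Lawson cone \cite{HL}. Put $l=3n$, $m=l+1$ and $P=H^n\subset\C^l$, and define
\[
C_n=\bigl\{\bigl(e^{is}z,\ il^{-1/2}|z|e^{-ils}\bigr):z\in P,\ s\in\R\bigr\}\subset\C^l\times\C.
\]
This is the Calabi product construction (see \cite{HK,LW}), applied to the singular cone $P$.

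\begin{prop}
The cone $C_n$ is special Lagrangian, and is invariant under no non-zero translation. Near a point at which exactly $j$ of the $n$ factors of $z$ vanish, $0\le j\le n-1$, it is ambiently diffeomorphic to $H^j\times\R^{m-3j}$. If $6n(3n+1)$ is not a square, in particular if $3\nmid n$, then $C_n$ is rigid.
\end{prop}
\begin{proof}
The map defining $C_n$ is an immersion of $(\C^l\setminus\{0\})\times\R$. On $\reg P\times\R$ it pulls $\lambda$ back to $|z|^2ds-|z|^2ds=0$, and $\Omega'$ back to $l^{-1/2}(l+1)|z|\vol_P\wedge ds$. The product of the three coordinates in a non-zero factor of $e^{is}z$ determines $e^{3is}$. So the fibres of the map on $(P\setminus\{0\})\times\R/2\pi\Z$ are the orbits of the free $\Z_3$-action
\[
(z,s)\longmapsto(\mu z,\ s-2\pi/3),\qquad\mu=e^{2\pi i/3}.
\]
Hence $C_n$ is a special Lagrangian cone satisfying (R1), with the stated local form. The translations preserving it form an isotropic subspace. This subspace is also complex, because $C_n$ is invariant under the non-real scalar $e^{2\pi i/m}$. So it is zero.

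We next find the homogeneous harmonic functions $r^\gamma\varphi$ on $P$ with $0\le\gamma\le2$ and $\varphi\in W^{1,2}(\Sigma_P)$, where $\Sigma_P$ is the regular part of the link. We allow complex values. The link of $H$ is a flat torus, on which the character $z_1^{k_1}z_2^{k_2}z_3^{k_3}$ has eigenvalue $\sum_{a<b}(k_a-k_b)^2$. The eigenvalues not exceeding $6$ are $0$, $2$ and $6$, corresponding to $\gamma=0,1,2$. Their eigenfunctions are respectively $1$, the $z_a$ and $\bar z_a$, and the $z_a\bar z_b$ with $a\ne b$.

On a cone, consider the Friedrichs extension of $-\Delta+r\partial_r$ for the weight $e^{-r^2/2}$. By Proposition \ref{spectrum} and separation of variables, it has a basis of eigenfunctions consisting of the $r^{\gamma_k}\varphi_k$ times Laguerre polynomials of degree $j$ in $r^2/2$, with eigenvalues $\gamma_k+2j$. On $H$, those with eigenvalue at most $2$ are the functions listed above and $|z|^2-3$. On $P$ the operator is the sum of the operators on the factors, so products of eigenfunctions form a basis. Since $r^\gamma\varphi$ has eigenvalue $\gamma$, we conclude that $\gamma\in\{0,1,2\}$, and that $r^\gamma\varphi$ is the restriction of a homogeneous polynomial of degree $\gamma$ in $z,\bar z$.

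The regular part of the link of $C_n$ is $(\Sigma_P\times\R/2\pi\Z)/\Z_3$, with the metric $\frac l{l+1}g_{\Sigma_P}+l\,ds^2$. An eigenfunction in $W^{1,2}$ with eigenvalue $2m=2(l+1)$ is therefore a sum of terms $\varphi(\sigma)e^{iks}$, $k\in\Z$, where $r^\gamma\varphi$ is harmonic on $P$ and
\[
\gamma(\gamma+l-2)=2l-\frac{k^2}{l+1},\qquad\varphi(\mu\sigma)=\mu^k\varphi(\sigma).
\]
In particular $\gamma\le2$. By averaging over $\Z_3$ we may assume that the polynomial representing $\varphi$ satisfies the second identity on all of $\C^l$. Write $(Z,Z_m)$ for the coordinates of $\C^l\times\C$. There are three cases.
\begin{itemize}
\item If $\gamma=2$, then $k=0$. A quadratic polynomial invariant under $\mu$ has type $(1,1)$, so the term is a combination of the $Z_a\bar Z_b$.
\item If $\gamma=1$, then $k=\pm(l+1)$. For $k=l+1\equiv1\pmod3$ the polynomial $\varphi$ is complex linear, and the term is a multiple of $\varphi(Z)\bar Z_m$. The other sign gives the complex conjugate.
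\item If $\gamma=0$, then $k^2=2l(l+1)=6n(3n+1)$, which we have excluded.
\end{itemize}
This proves (R2). Finally, if $3\nmid n$ then $3$ divides $6n(3n+1)$ exactly once, so this number is not a square.
\end{proof}

\begin{rem}
The cone $H\times H$ is not rigid: the harmonic function $\re(z_1z_4)$ is not invariant under $\mu$, and so is not the restriction of a Hermitian form. Thus for $n\ge4$ prime to $3$, our theorems apply to $C_n$ although some of its singularities are modelled on non-rigid cones.
\end{rem}

\begin{thebibliography}{99}
\bibitem{Allard} W. K. Allard, On the first variation of a varifold, Ann. of Math. 95 (1972), 417--491.
\bibitem{AA} W. K. Allard and F. J. Almgren, On the radial behavior of minimal surfaces and the uniqueness of their tangent cones, Ann. of Math. 113 (1981), 215--265.
\bibitem{Almgren} F. J. Almgren, \emph{Almgren's Big Regularity Paper}, World Scientific, 2000. See also C. De Lellis and E. Spadaro, Regularity of area minimizing currents III: blow-up, Ann. of Math. 183 (2016).
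\bibitem{Bellettini} C. Bellettini, Uniqueness of tangent cones to positive-$(p,p)$ integral cycles, Duke Math. J. 163 (2014).
\bibitem{ChenLien} W.-C. Chen and C.-K. Lien, Obstructed Harvey--Lawson cones and logarithmic special Lagrangian singularities, arXiv:2611.30082.
\bibitem{CL} T. C. Collins and Y. Li, Uniqueness of some cylindrical tangent cones to special Lagrangians, Geom. Funct. Anal. 33 (2023).
\bibitem{DMS} C. De Lellis and A. Skorobogatova, The fine structure of the singular set of area-minimizing integral currents I, II, arXiv:2304.11552, 2304.11555; C. De Lellis, P. Minter and A. Skorobogatova, Part III, arXiv:2304.11553. See Theorem 1.1 of Part II. There is independent work of B. Krummel and N. Wickramasekera.
\bibitem{Donaldson} S. K. Donaldson, An application of gauge theory to four-dimensional topology, J. Differential Geom. 18 (1983), 279--315.
\bibitem{HL} R. Harvey and H. B. Lawson, Calibrated geometries, Acta Math. 148 (1982), 47--157.
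\bibitem{HK} M. Haskins and N. Kapouleas, Twisted products and $SO(p)\times SO(q)$-invariant special Lagrangian cones, arXiv:1005.1419.
\bibitem{HS} D. Hoffman and J. Spruck, Sobolev and isoperimetric inequalities for Riemannian submanifolds, Comm. Pure Appl. Math. 27 (1974), 715--727.
\bibitem{Imagi} Y. Imagi, A uniqueness theorem for gluing calibrated submanifolds, arXiv preprint, 2011.
\bibitem{Joyce} D. Joyce, Special Lagrangian submanifolds with isolated conical singularities I, II, Ann. Global Anal. Geom. 25 (2004).
\bibitem{LW} H. Li and X. Wang, Calabi product Lagrangian immersions in complex projective space and complex hyperbolic space, arXiv:1010.0956.
\bibitem{Li} Y. Li, Uniqueness of tangent cones with immersed special Legendrian links, arXiv:2610.10790.
\bibitem{MS} J. H. Michael and L. Simon, Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$, Comm. Pure Appl. Math. 26 (1973), 361--379.
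\bibitem{Neves} A. Neves, Singularities of Lagrangian mean curvature flow: zero-Maslov class case, Invent. Math. 168 (2007), 449--484.
\bibitem{Simon} L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, Ann. of Math. 118 (1983), 525--571.
\bibitem{Simon2} L. Simon, Uniqueness of some cylindrical tangent cones, Comm. Anal. Geom. 2 (1994), 1--33.
\bibitem{Sz} G. Sz\'ekelyhidi, Uniqueness of certain cylindrical tangent cones, arXiv:2012.02065.
\bibitem{White} B. White, Tangent cones to two-dimensional area-minimizing integral currents are unique, Duke Math. J. 50 (1983), 143--160.
\bibitem{Ye} G. Ye, Regularity of exact special Lagrangians near stable cylindrical cones, arXiv:2612.10329.
\end{thebibliography}
\end{document}
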